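\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbf Z}
\newcommand{\z}{\mathbf z}
\newcommand{\Bc}{\mathscr B}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Nc}{\mathcal N}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jet}{\mathrm j}
\DeclareMathOperator{\dv}{div}
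\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}

\title[An energy method for fractional transport noise]{An energy method for fractional transport noise with H\"older coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove well-posedness and stability for nondegenerate parabolic equations on the torus with measurable coefficients and a transport noise driven by a fractional Brownian motion of Hurst index $H\in(1/4,1/2)$. The noise coefficients, and the divergence of the vector fields, are only assumed to be H\"older continuous of order $\gamma>\frac1{2H}-1$. This is less than one derivative, where the rough path theory uses three or more. We construct a random $C^1$ change of variables which turns the equation into a classical parabolic equation with measurable coefficients. The key estimate comes from a forward--backward martingale decomposition. The exponent is optimal: for $\gamma=\frac1{2H}-1$ the solutions of the regularized equations can lose their initial datum instantaneously. The result extends to the two-dimensional Navier--Stokes equations in vorticity form.
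\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One attraction of the energy method is how little it asks of the coefficients of an equation. For a parabolic equation in divergence form, a bounded, measurable and elliptic leading coefficient is enough for a complete theory of weak solutions \cite{LSU}. This feature survives the addition of a transport noise of It\^o type. In the variational theory of Pardoux \cite{Pa} and Krylov--Rozovskii \cite{KR}, the vector fields in front of the noise need only be bounded and measurable, provided stochastic parabolicity holds.

Much more is required when the driving signal is not a semimartingale. The rough path theory of Lyons \cite{Ly} was first applied to such equations through flow transformations \cite{CF}, and later through the unbounded rough drivers of \cite{BG,DGHT}. In the latter framework, Hocquet and Hofmanov\'a \cite{HH} extended the energy method to geometric rough paths of finite $p$-variation, $p<3$. Their assumptions on the deterministic part of the equation are the classical ones, but the noise vector fields have to belong to $W^{3,\infty}$. Hypotheses of this strength are standard in the subsequent literature, which is surveyed in \cite{HHN}, and they grow with the roughness of the signal: the recent theory of Nilssen and Vean \cite{NV} for transport equations uses $W^{\lfloor p\rfloor+1,\infty}$. Works on fluids with rough or fractional transport noise \cite{HLN,LS,BCL} also deal with regular vector fields.

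There is thus a gap of three derivatives between the It\^o theory and the rough theory. For ordinary differential equations driven by a fractional Brownian motion, stochastic sewing has been used to go below the deterministic regularity thresholds \cite{MP,MM}, although for $H<1/2$ these results still require more than one derivative. The purpose of this paper is to determine how much H\"older regularity a parabolic equation with fractional transport noise really needs.

\bigskip
\paragraph{\bfseries Parabolic equations with fractional transport noise.}
We study
\begin{equation}\label{eq}
\left\{\begin{aligned}
&\mathrm du=A(t,x)u\dd t+\Lc_ku\dd\Z^k\quad\text{on }[0,T]\times\T^d,\\
&u(0)=u_0\in L^2,
\end{aligned}\right.
\end{equation}
where repeated indices are summed and
\[
Au=\partial_i(a^{ij}\partial_ju)+b^i\partial_iu+cu,\qquad
\Lc_k=\sigma_k(x)\cdot\nabla+\nu_k(x),\quad 1\le k\le K.
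\]
Here $\Z$ is the canonical geometric lift of a $K$-dimensional fractional Brownian motion $Z$ with Hurst index $H\in(1/4,1/2)$, and $a,b,c$ satisfy the classical assumptions. We show that the critical regularity of the noise coefficients is
\[
\gamma_H:=\frac1{2H}-1\in(0,1).
\]
If $\sigma$, $\dv\sigma$ and $\nu$ belong to $C^\gamma$ for some $\gamma>\gamma_H$, then \eqref{eq} is well posed in the energy space (Theorems \ref{thm:solvability} and \ref{thm:stability}). No nondegeneracy, commutativity or smallness of the noise is assumed. For $\gamma=\gamma_H$ the result fails, even for divergence-free fields and $A=\frac12\Delta$ (Theorem \ref{thm:sharp}).

As $H\uparrow1/2$ the threshold tends to $0$, in line with the It\^o theory. As $H\downarrow1/4$, where the canonical lift ceases to exist \cite{CQ}, it tends to $1$. In particular, divergence-free Lipschitz fields are admissible for every $H\in(1/4,1/2)$.

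The exponent can be guessed as follows. The noise moves a particle over a distance $\ell$ in a time $\ell^{1/H}$, which is much shorter than the time $\ell^2$ taken by the diffusion. Before the diffusion acts at scale $\ell$, the particle has therefore made $N=\ell^{2-1/H}$ steps of length $\ell$. Each step distorts a ball of radius $\ell$ by a relative amount $\ell^\gamma$. If these distortions add up like a random walk, their total is $\ell^\gamma\sqrt N=\ell^{\gamma-\gamma_H}$.

\bigskip
\paragraph{\bfseries A notion of solution based on moving test functions.}
For H\"older vector fields, neither the flow of the noise nor the expansion in the operators $\Lc_k\Lc_l$ used in \cite{HH} is available. Instead, for each time $t$ we follow the noise from time $0$ to time $t$, and at the intermediate time $r$ we regularize its coefficients at scale $\sqrt{t-r}$. We show that this produces a $C^1$ change of variables $U_t$. It does not remove the noise completely. However, what is left is a divergence form operator with bounded coefficients and skew-symmetric principal part, which the energy method absorbs however large it is. The change of variables and the remainder together play the role of a rough path lift. They depend only on the noise, and the solution is a continuous function of them.

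The probabilistic input is the random walk bound described above. It has to be proved along the trajectories of a nonlinear equation whose driver has memory. For this we use that, when $H<1/2$, the fractional Brownian motion is an antisymmetric additive functional of a reversible Markov process.

Several of these ingredients have a history. Our martingale decomposition is a discrete form of that of Lyons and Zheng \cite{LZ}. Representations of $Z$ by Ornstein--Uhlenbeck processes go back to \cite{CC}, and the reversible one used here expresses the reflection positivity studied in \cite{JNO}. Following a regularized flow scale by scale is familiar from \cite{CV,Si,AV}, and writing a drift as the divergence of a skew-symmetric matrix from \cite{Os}. Square-root cancellations caused by sweeping were recently exploited in \cite{CHR}, for ordinary differential equations with spatially random fields.

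\subsection*{Outline of the paper}
Section \ref{sec:prelim} contains the definitions and the main results. The probabilistic estimates are proved in Section \ref{sec:flows}, and the deterministic energy estimates in Section \ref{sec:energy}. The lift is constructed in Section \ref{sec:lift}, and the well-posedness results are deduced in Section \ref{sec:existence}. Section \ref{sec:sharp} shows that the exponent is optimal. Two auxiliary lemmas are proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Let $I=[0,T]$ and $\T^d=\R^d/\mathbb Z^d$. Function spaces are taken over $\T^d$, the $L^2$ pairing is $\langle\cdot,\cdot\rangle$, and matrices carry the operator norm. The energy space is
\[
\Bc:=C(I;L^2)\cap L^2(I;W^{1,2}).
\]
We write $\jet f=(f,\nabla f)\in\R^{1+d}$. A matrix field $\mathsf A$ defines an operator $\mathcal A$ by
\[
\langle\mathcal Af,g\rangle=\int_{\T^d}\jet g\cdot\mathsf A\,\jet f\dd x,\qquad
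\mathsf A=\begin{pmatrix}\mathsf A_{00}&\mathsf A_{01}\\ \mathsf A_{10}&\mathsf A_{11}\end{pmatrix}.
\]
We call the $d\times d$ block $\mathsf A_{11}$ the \emph{principal block}. The operator $A$ in \eqref{eq} corresponds to $\mathsf A_{00}=c$, $\mathsf A_{01}=b^{\top}$, $\mathsf A_{10}=0$ and $\mathsf A_{11}=-a$.

Fix $p\in(1/H,4)$. For a geometric $p$-rough path $\z$, we denote by $\|\z\|_W$ its homogeneous $p$-variation norm on the interval $W$. This norm is invariant under time reversal. We use the following standard facts from \cite{CQ} and \cite[Chapters 9--11 and 15]{FV}.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} The lifts of the piecewise linear interpolations of $Z$ converge in probability to $\Z$ as the mesh tends to $0$. The variable $\|\Z\|_{[s,t]}$ has the law of $(t-s)^H\|\Z\|_{[0,1]}$, and all its moments are finite.
\item\label{R2} Let $V_k$ be smooth periodic vector fields and $M_k$ smooth periodic matrix fields. The equation $\mathrm dX=V_k(X)\dd\z^k$ generates a flow of smooth diffeomorphisms. The flow, the integrals $\int M_k(X)\dd\z^k$ and the solution of $\mathrm d\Gamma=M_k(X)\Gamma\dd\z^k$, together with their space derivatives, depend continuously on $(V,M,\z)$, uniformly in the time and space variables. In particular, as for Lipschitz drivers, divergence-free fields generate volume-preserving flows, and the reversed driver retraces the trajectories.
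\item\label{R3} Suppose that $V,M$ are bounded by $R$ in $C^6_b(\R^d)$ and that $\|\z\|_W\le1$. Then the final point of $X$ and the integral $\int_WM_k(X)\dd\z^k$ are Lipschitz functions of the initial point and of $(V,M)\in C^6_b$, and the integral is bounded. For $\epsilon\in[0,1]$, the solution of $\mathrm d\Gamma=\epsilon M_k(X)\Gamma\dd\z^k$ started from the identity satisfies, at the end of $W$,
\[
\Big|\Gamma-1-\epsilon\int_WM_k(X)\dd\z^k\Big|\le C\epsilon^2.
\]
All the constants depend only on $R$, $p$ and the dimensions.
\end{enumerate}
The last inequality follows by expanding $\Gamma$ in the iterated integrals of $\int M_k(X)\dd\z^k$, which decay factorially.

\subsection{Frames and lifts}
A \emph{frame} is an operator of the form
\[
Uf=(e^\mu f)\circ\phi^{-1},
\]
where $\phi$ is an orientation-preserving $C^1$ diffeomorphism of $\T^d$, and both $\mu$ and $\rho:=\det D\phi$ are $C^1$. Frames form a group, and each of them is an automorphism of $L^2$ and of $W^{1,2}$. The inverse adjoint
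\[
U^\dagger g:=(U^{-1})^*g=(e^{-\mu}\rho^{-1}g)\circ\phi^{-1}
\]
is again a frame. With $J=D\phi$, we have $(\jet Uf)\circ\phi=\Lambda\,\jet f$ and $\rho\,(\jet U^\dagger g)\circ\phi=\Lambda^\dagger\jet g$, where
\begin{equation}\label{Lambda}
\Lambda=e^{\mu}\begin{pmatrix}1&0\\J^{-\top}\nabla\mu&J^{-\top}\end{pmatrix},\qquad
\Lambda^\dagger=e^{-\mu}\begin{pmatrix}1&0\\-J^{-\top}\nabla(\mu+\log\rho)&J^{-\top}\end{pmatrix}.
\end{equation}
Since $\langle U^{-1}\mathcal AUf,g\rangle=\langle\mathcal AUf,U^\dagger g\rangle$, the operator $U^{-1}\mathcal AU$ is defined by the matrix
\begin{equation}\label{pullback}
U^\#\mathsf A:=(\Lambda^\dagger)^\top(\mathsf A\circ\phi)\Lambda,\qquad\text{and}\qquad
(U^\#\mathsf A)_{11}=J^{-1}(\mathsf A_{11}\circ\phi)J^{-\top}.
\end{equation}
Thus $U^\#$ preserves both ellipticity and skew-symmetry of the principal block.

We equip the frames with the distance
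\[
\mathbf d(U,\tilde U)=\sup_x\big(\dist(\phi,\tilde\phi)+|\Lambda-\tilde\Lambda|+|\Lambda^\dagger-\tilde\Lambda^\dagger|\big),
\]
and we set $|U|=\mathbf d(U,\id)$ and $[U]=1+\sup_x(|\Lambda|+|\Lambda^\dagger|)$. If frames converge, then they converge strongly as operators on $L^2$ and on $W^{1,2}$, and so do their inverses. Moreover $h\circ\phi$ then converges in $L^q$ for every $h\in L^q$, $q<\infty$. These facts are clear for smooth functions and follow in general by density.

The product $\tilde UU$ has diffeomorphism $\tilde\phi\circ\phi$ and matrices $(\tilde\Lambda\circ\phi)\Lambda$ and $(\tilde\Lambda^\dagger\circ\phi)\Lambda^\dagger$. Hence multiplication is continuous, and
\begin{equation}\label{product}
\mathbf d(\tilde UU,U)\le[U]\,|\tilde U|,\qquad[\tilde UU]\le(1+|\tilde U|)[U].
\end{equation}
It follows that \emph{if $\sum_n|U_n|<\infty$, then $U_n\cdots U_1$ converges to a frame}. Indeed, $\phi$, $\Lambda$ and $\Lambda^\dagger$ converge uniformly by \eqref{product}, and the limiting matrices are invertible. By \eqref{Lambda}, $\phi$, $\mu$ and $\log\rho$ converge in $C^1$. The limiting map is a local diffeomorphism of degree one, hence a diffeomorphism.

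\begin{definition}
A \emph{lift} is a pair $\mathbf U=(U,\mathsf R)$, where $(U_t)_{t\in I}$ is a continuous path of frames with $U_0=\id$, and $\mathsf R$ is a bounded measurable matrix field on $I\times\T^d$ whose principal block is skew-symmetric. The distance between two lifts is $\sup_t\mathbf d(U_t,\tilde U_t)+\sup_{t,x}|\mathsf R-\tilde{\mathsf R}|$.
\end{definition}

\begin{definition}\label{def:sol}
Let $\mathbf U$ be a lift and let $\mathcal R_t$ be the operator defined by $\mathsf R_t$. A \emph{weak solution driven by $\mathbf U$} is a function $u\in\Bc$ such that, for all $g\in W^{1,2}$ and $t\in I$,
\[
\langle u_t,U_t^\dagger g\rangle=\langle u_0,g\rangle+\int_0^t\Big(\langle A_su_s,U_s^\dagger g\rangle+\langle\mathcal R_sU_s^{-1}u_s,g\rangle\Big)\dd s.
\]
\end{definition}

To relate this to \eqref{eq}, let $\Lc$ have smooth coefficients and let $z$ be a Lipschitz path. Suppose that the lift is smooth in $x$, that $U$ is Lipschitz in $t$, and that
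\begin{equation}\label{represent}
\partial_tU_t=\dot z^k_t\,\Lc_kU_t-U_t\mathcal R_t.
\end{equation}
Apply the chain rule to $u=Uv$. It shows that $\partial_tu=Au+\dot z^k\Lc_ku$ if and only if $\partial_tv=(U^{-1}AU+\mathcal R)v$. So under \eqref{represent}, Definition \ref{def:sol} describes the usual weak solution of the equation driven by $z$, which we call the \emph{classical solution}.

\subsection{Assumptions on the coefficients and the main results}

\begin{assumption}\label{ass:A}
The matrix $a$ is bounded and measurable on $I\times\T^d$, and $a^{ij}\xi_i\xi_j\ge\lambda|\xi|^2$ for some $\lambda>0$. Moreover $b\in L^{2r_0}(I;L^{2q_0})$ and $c\in L^{r_0}(I;L^{q_0})$, where $r_0,q_0\in(1,\infty)$ and $\frac1{r_0}+\frac d{2q_0}\le1$.
\end{assumption}

\begin{assumption}\label{ass:L}
We have $H\in(1/4,1/2)$ and $\gamma\in(\gamma_H,1)$, and $\Lc=(\Lc_k)_{k\le K}$ belongs to the space $\Nc^\gamma$ defined by the norm
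\[
|\Lc|_{\Nc^\gamma}:=|\sigma|_{C^\gamma}+|\dv\sigma|_{C^\gamma}+|\nu|_{C^\gamma}.
\]
\end{assumption}

In other words, both $\Lc_k$ and its adjoint have $\gamma$-H\"older coefficients. In Section \ref{sec:lift} we associate with $\Lc$ and $\Z$ an explicit pair $\mathbf U(\Lc)$, given by an infinite product and a series.

\begin{theorem}\label{thm:solvability}
Under Assumption \ref{ass:L}, there is an event of probability one, depending only on $\Lc$, on which $\mathbf U(\Lc)$ is well defined and is a lift. This lift is adapted to $Z$. On the same event, for every $A$ satisfying Assumption \ref{ass:A} and every $u_0\in L^2$, there is a unique weak solution $u=u(\Lc)$ driven by $\mathbf U(\Lc)$, and
\[
\|u\|_{\Bc}\le C|u_0|_{L^2}
\]
with a finite random constant independent of $u_0$. If $2\nu=\dv\sigma$, in particular for incompressible transport noise, then
\begin{equation}\label{energy}
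|u_t|_{L^2}^2=|u_0|_{L^2}^2+2\int_0^t\langle A_su_s,u_s\rangle\dd s,\qquad t\in I.
\end{equation}
\end{theorem}

The next theorem shows that $u(\Lc)$ is the unique continuous extension of the rough path solution. In particular, it does not depend on the choices made in the construction of the lift.

\begin{theorem}\label{thm:stability}
Let Assumptions \ref{ass:A} and \ref{ass:L} hold.
\begin{enumerate}[label=(\alph*)]
\item Let $(\Lc^{(m)})$ be a bounded sequence in $\Nc^\gamma$ whose coefficients converge uniformly to those of $\Lc$. Then $\mathbf U(\Lc^{(m)})\to\mathbf U(\Lc)$ in probability, and $u(\Lc^{(m)})\to u(\Lc)$ in $\Bc$ in probability.
\item Suppose that $\Lc$ has smooth coefficients. Then, almost surely, for every sequence of Lipschitz paths $z^m$ converging to $\Z$ as $p$-rough paths, the classical solutions driven by $z^m$ converge in $\Bc$ to $u(\Lc)$.
\end{enumerate}
\end{theorem}

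The condition $\gamma>\gamma_H$ cannot be relaxed, even to an equality.

\begin{theorem}\label{thm:sharp}
Let $H\in(1/4,1/2)$, $d=K=2$, $A=\frac12\Delta$ and $\nu=0$. There exists $w\in C^{\gamma_H}(\T)$ with the following property. Let $w_m$ be smooth functions converging uniformly to $w$, and let $u^m$ be the solution of \eqref{eq} with the divergence-free fields
\[
\sigma_1=(0,1),\qquad\sigma_2=(w_m(x_2),0).
\]
Then for every $u_0\in L^2$ and $t\in(0,T]$, with $\bar u_0(x_2)=\int_\T u_0\dd x_1$,
\[
u^m_t\longrightarrow(e^{t\Delta/2}\bar u_0)(x_2+Z^1_t)\qquad\text{in }L^2(\Omega\times\T^2).
\]
In particular, if $u_0\ne\bar u_0$, no subsequence of $(u^m)$ converges in $\Bc$ in probability.
\end{theorem}

Since the lift does not depend on $A$, it can also be used for nonlinear equations. We give one example.

\begin{corollary}\label{cor:NS}
Let $d=2$, $\nu=0$ and $\dv\sigma=0$. Theorems \ref{thm:solvability} and \ref{thm:stability} remain true for the Navier--Stokes equations in vorticity form, that is, with $Au$ replaced by $\Delta u-(\nabla^\perp\Delta^{-1}u)\cdot\nabla u$.
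\end{corollary}

\begin{remark}
In Theorem \ref{thm:solvability}, $A$ and $u_0$ may depend on the whole trajectory of $Z$. Moreover, $U^{-1}u$ solves a classical parabolic equation, so the classical regularity theory applies to it. For instance, if $\frac1{r_0}+\frac d{2q_0}<1$, the De Giorgi--Nash theorem \cite[Chapter III]{LSU} shows that $u$ is continuous on $(0,T]\times\T^d$ and H\"older continuous in $x$.
\end{remark}

\begin{remark}
The assumptions of \cite{HH} on the coefficients imply ours. On the other hand, \cite{HH} treats every geometric rough path with $p<3$ and works on $\R^d$. Our results use the law of $Z$ and the compactness of the torus, and the exceptional null set depends on $\Lc$.
\end{remark}

\section{Analysis of fractional flows}\label{sec:flows}

In this section we show that the linearized flow of a noise regularized at scale $\ell$ stays close to the identity for a time $\ell^2$.

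\subsection{A forward--backward decomposition}

\begin{lemma}\label{lem:LZ}
Let $V_k$ be smooth divergence-free vector fields on a torus, and let $F_k$ be smooth matrix fields. Fix $\tau,\ell>0$ and set $t_n=t_0+n\tau$. Let $X(x)$ solve $\mathrm dX=V_k(X)\dd\Z^k$ with $X_{t_0}=x$, and define
\[
g_n=\mathbf 1\big\{\|\Z\|_{[t_n,t_{n+1}]}\le\ell\big\}\int_{t_n}^{t_{n+1}}F_k(X)\dd\Z^k .
\]
Suppose that $|g_n|\le C_0$ for all $n$. Then for all $q\ge2$ and $i<j$,
\[
\int\E\Big|\sum_{n=i}^{j-1}g_n\Big|^q\dd x\le C\,C_0^q\,(j-i)^{q/2},
\]
where $C$ depends only on $q$ and the size of the matrices.
\end{lemma}

\begin{proof}
We may realize $Z$ as in Lemma \ref{lem:OU}, and we use the $\sigma$-fields $\mathcal Y^\pm_s$ given there. Regard $x$ as a uniform random variable independent of everything else. The flow preserves volume for each realization of $Z$. Hence each $\xi_n:=X_{t_n}$ is also uniform and independent of the $\sigma$-field generated by all the $\mathcal Y_s^\pm$. Set
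\[
\mathcal P_n=\sigma(\xi_n)\vee\mathcal Y^-_{t_n},\qquad\mathcal F_n=\sigma(\xi_n)\vee\mathcal Y^+_{t_n}.
\]
Given the increments of $Z$ on $[t_n,t_{n+1}]$, each of $\xi_n,\xi_{n+1}$ determines the other. Therefore $(\mathcal P_n)$ increases, $(\mathcal F_n)$ decreases, and $g_n$ is measurable with respect to both $\mathcal P_{n+1}$ and $\mathcal F_n$.

There is a bounded measurable function $G$, independent of $n$, such that
\[
g_n=G(\xi_n,Z_{t_n+\cdot}-Z_{t_n}).
\]
The reversed driver retraces the trajectory, which changes the sign of the integral and leaves the indicator unchanged. Hence
\[
g_{n-1}=-G(\xi_n,Z_{t_n-\cdot}-Z_{t_n}).
\]
By Lemma \ref{lem:OU} and the independence of $\xi_n$, we obtain
\[
h_n:=\E[g_n\mid\mathcal P_n]=-\E[g_{n-1}\mid\mathcal F_n],
\]
where the second equality holds for $n\ge1$. Now write
\[
2\sum_{n=i}^{j-1}g_n=\sum_{n=i}^{j-1}(g_n-h_n)+\sum_{n=i}^{j-1}(g_n+h_{n+1})+h_i-h_j.
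\]
The first sum on the right is a sum of martingale differences for $(\mathcal P_n)$. The second is a sum of reverse martingale differences for $(\mathcal F_n)$. All the summands are bounded by $2C_0$, so Burkholder's inequality gives the claim.
\end{proof}

\subsection{Estimates on the diffusive time scale}
Fix $R\ge1$ and $\ell\in(0,1]$. We say that a function $F(\theta,x)$ on $[0,1]\times\T^d$ has \emph{order $\beta$} if it is affine in $\theta$, smooth in $x$, and
\[
|\nabla_x^jF|\le R\,\ell^{\beta-j},\qquad0\le j\le6.
\]

\begin{proposition}\label{pro:cocycle}
Let $\gamma\in(\gamma_H,1)$ and $0<\kappa<\gamma-\gamma_H$. Let $V_k$ be vector fields and $M_k$ square matrix fields. Assume that $V$ and $\dv V$ have order $0$, and that $DV$, $\nabla\dv V$ and $M$ have order $\gamma-1$. For $0<t-s\le\ell^2$, consider
\[
\mathrm dX=V_k(\theta,X)\dd\Z^k,\quad X_s=x,\qquad\mathrm d\Gamma=M_k(\theta,X)\Gamma\dd\Z^k,\quad\Gamma_s=1.
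\]
Then for every $Q>0$,
\[
\PP\Big(\sup_{\theta,x}|\Gamma_t-1|>\ell^\kappa\Big)\le C\ell^Q,
\]
where $C$ depends only on $Q,R,H,\gamma,\kappa$ and the dimensions.
\end{proposition}

\begin{proof}
We may assume throughout that $\ell$ is small in terms of these parameters.

\emph{Step 1: reduction to divergence-free fields.}
Let $\varpi(y)=\sin(2\pi y)/(2\pi)$. On $\T^d\times\T$ consider the fields
\[
\big(\varpi'(y)V_k(\theta,x),\,-\varpi(y)\dv V_k(\theta,x)\big).
\]
They are divergence-free. Up to a change of $R$, they have order $0$ and their derivatives have order $\gamma-1$. Their flow leaves $\{y=0\}$ invariant and coincides there with the flow of $V$. Since the conclusion is uniform in the initial point, we may assume that $\dv V=0$. We keep the notation $d$ for the dimension.

Next we replace $M$ by the block diagonal matrix $\operatorname{diag}(M,DV)$. The Jacobian matrix of the flow is then a diagonal block of $\Gamma$.

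\emph{Step 2: one time step.}
Choose $\alpha\in(1/4,H)$ and $\delta>0$ such that
\[
\kappa':=\gamma-\delta+1-\frac1{2\alpha}>\kappa.
\]
Set $N=\lceil\ell^{2-1/\alpha}\rceil$ and $\eta=\ell^{\gamma-\delta}$, so that
\begin{equation}\label{etaN}
N\le2\ell^{-2},\qquad\eta\sqrt N\le2\ell^{\kappa'}.
\end{equation}
Let $t_n=s+n(t-s)/N$. The steps have length at most $\ell^{1/\alpha}$. By \ref{R1}, the event
\[
\Omega_1=\big\{\|\Z\|_{[t_n,t_{n+1}]}\le\ell\ \text{ for }0\le n<N\big\}
\]
satisfies $\PP(\Omega_1^c)\le C_qN\ell^{q(H/\alpha-1)}$ for every $q$. Hence $\PP(\Omega_1^c)\le C\ell^Q$.

For $i\le j$, define the following functions of $(\theta,x)$:
\[
\Gamma_{ij}=\Gamma_{t_j}\Gamma_{t_i}^{-1},\qquad a_n=\ell^{-\gamma}\int_{t_n}^{t_{n+1}}M_k(\theta,X)\dd\Z^k,\qquad S_{ij}=\sum_{n=i}^{j-1}a_n.
\]
Divide both the space variable and the driver by $\ell$. The fields $V(\theta,\ell\,\cdot)$ and $\ell^{1-\gamma}M(\theta,\ell\,\cdot)$ are bounded in $C^6_b$, so we can apply \ref{R3} with $\epsilon=\ell^\gamma$. On the event $\{\|\Z\|_{[t_n,t_{n+1}]}\le\ell\}$ it gives
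\begin{equation}\label{onestep}
|a_n|\le C,\qquad|\Gamma_{n,n+1}-1-\ell^\gamma a_n|\le C\ell^{2\gamma}\le\eta^2.
\end{equation}
It also shows that the flow map from $t_n$ to $t_{n+1}$ is $C\ell$-Lipschitz in $\theta$. Finally, as a function of $(\theta,X_{t_n})$, the matrix $a_n$ is $C$-Lipschitz in the first variable and $C\ell^{-1}$-Lipschitz in the second.

\emph{Step 3: cancellations on average.}
Let
\[
\Xi=\sum_{0\le i<j\le N}\int_0^1\!\!\int_{\T^d}\frac{|S_{ij}|^q}{(j-i)^{q/2}}\dd x\dd\theta .
\]
Lemma \ref{lem:LZ}, applied for each $\theta$, and \eqref{onestep} give $\E[\mathbf 1_{\Omega_1}\Xi]\le C_qN^2$. We fix $q>10(d+1)/\delta$ so large that, by Markov's inequality, the event
\[
\Omega_2=\Omega_1\cap\{\Xi\le\ell^{-q\delta/2}\}
\]
satisfies $\PP(\Omega_2^c)\le C\ell^Q$.

\emph{Step 4: cancellations everywhere.}
We work on $\Omega_2$ and prove by induction on $m\le N$ that
\begin{equation}\label{induction}
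\sup_{\theta,x}|\Gamma_{ij}-1|\le2\eta\sqrt{j-i}\qquad\text{for }0\le i\le j\le m.
\end{equation}
By \eqref{etaN} the right hand side is at most $4\ell^{\kappa'}\le\ell^\kappa\le1$. So the case $m=N$ proves the proposition. The case $m=0$ is trivial.

Assume \eqref{induction} for $m-1$. The map $x\mapsto X_{t_i}$ is onto, and the Jacobian matrix is a block of $\Gamma$. Hence the flow maps from $t_i$ to $t_j$ are $2$-Lipschitz for $i\le j\le m-1$. Changing the parameter one step at a time, we also see that $X_{t_n}$ is $CN\ell$-Lipschitz in $\theta$ for $n\le m-1$. By Step 2, each $S_{ij}$ with $j\le m$ is therefore Lipschitz in $(\theta,x)$, with constant
\[
CN(\ell^{-1}+N)\le\ell^{-5}.
\]
Suppose that $|S_{ij}|>\ell^{-\delta}\sqrt{j-i}$ at some point. Then $|S_{ij}|\ge\frac12\ell^{-\delta}\sqrt{j-i}$ on a set of measure at least $c\,\ell^{5(d+1)}$, so that
\[
\Xi\ge c\,2^{-q}\ell^{5(d+1)-q\delta}>\ell^{-q\delta/2}.
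\]
This is impossible on $\Omega_2$. Hence $|\ell^\gamma S_{ij}|\le\eta\sqrt{j-i}$ for all $(\theta,x)$ and $i<j\le m$. By \eqref{etaN} we have $\eta\sqrt N(1+2\lceil\log_2N\rceil)\le1$. Lemma \ref{lem:product} and \eqref{onestep} now give \eqref{induction} for $m$.
\end{proof}

\section{The energy inequality}\label{sec:energy}

This section is deterministic. We first recall the classical theory. Call a matrix field $\mathsf A$ on $I\times\T^d$ \emph{parabolic} if $-\mathsf A_{11}$ is bounded and uniformly elliptic, $\mathsf A_{01},\mathsf A_{10}\in L^{2r_0}(I;L^{2q_0})$, and $\mathsf A_{00}\in L^{r_0}(I;L^{q_0})$. The space $\Bc$ embeds into $L^{2r_0/(r_0-1)}(I;L^{2q_0/(q_0-1)})$. By H\"older's inequality, the associated operator $\mathcal A$ is thus bounded from $\Bc$ to
\[
\mathscr F:=L^2(I;W^{-1,2})+L^{\frac{2r_0}{r_0+1}}\big(I;L^{\frac{2q_0}{q_0+1}}\big).
\]
For $v_0\in L^2$ and $f\in\mathscr F$, the equation $\partial_tv=\mathcal Av+f$ has a unique weak solution $v\in\Bc$, and
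\begin{equation}\label{LSU}
\|v\|_\Bc\le C\big(|v_0|_{L^2}+\|f\|_{\mathscr F}\big).
\end{equation}
The constant depends on $\mathsf A$ only through the ellipticity constant and the norms of the blocks. See \cite[Chapter III, \S\S2--4]{LSU}; the proofs apply on the torus and do not use the symmetry of $\mathsf A_{11}$.

\begin{proposition}\label{pro:energy}
Let Assumption \ref{ass:A} hold and let $u_0\in L^2$. For every lift $\mathbf U$ there is a unique weak solution $u$ driven by $\mathbf U$, and $\|u\|_\Bc\le C(A,\mathbf U)|u_0|_{L^2}$. The map $\mathbf U\mapsto u\in\Bc$ is continuous.
\end{proposition}

\begin{proof}
The map $u\mapsto v=U^{-1}u$ is an automorphism of $\Bc$. Definition \ref{def:sol} says exactly that $v$ is a weak solution of $\partial_tv=\tilde{\mathcal A}v$, $v(0)=u_0$, where $\tilde{\mathcal A}$ is defined by
\[
\tilde{\mathsf A}=U^\#\mathsf A+\mathsf R .
\]
By \eqref{pullback} and the skew-symmetry of $\mathsf R_{11}$, the matrix $-\tilde{\mathsf A}_{11}$ is bounded and uniformly elliptic. Since $\Lambda$ and $\Lambda^\dagger$ are block lower triangular,
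\[
|\tilde{\mathsf A}_{01}|+|\tilde{\mathsf A}_{10}|\le C(1+|b|\circ\phi),\qquad|\tilde{\mathsf A}_{00}|\le C(1+|b|\circ\phi+|c|\circ\phi).
\]
Thus $\tilde{\mathsf A}$ is parabolic. Existence, uniqueness and the estimate follow.

Now let $\mathbf U^m\to\mathbf U$. The matrices $\tilde{\mathsf A}^m$ are parabolic with uniform constants. Their principal blocks converge in measure to $\tilde{\mathsf A}_{11}$, and the other blocks converge in their respective norms. Hence $(\tilde{\mathcal A}^m-\tilde{\mathcal A})v\to0$ in $\mathscr F$. Since
\[
\partial_t(v^m-v)=\tilde{\mathcal A}^m(v^m-v)+(\tilde{\mathcal A}^m-\tilde{\mathcal A})v,
\]
the estimate \eqref{LSU} gives $v^m\to v$ in $\Bc$. Finally,
\[
u^m-u=U^m(v^m-v)+(U^m-U)v.
\]
The first term tends to $0$ in $\Bc$. The second tends to $0$ in $L^2(I;W^{1,2})$ by dominated convergence, and in $C(I;L^2)$ because $\{v_t:t\in I\}$ is compact in $L^2$.
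\end{proof}

\section{Construction of the lift}\label{sec:lift}

\subsection{Estimates at a single scale}
Suppose first that $\Lc$ has smooth coefficients, and let $\z$ be a geometric $p$-rough path. The \emph{propagator} $P_{[s,t]}$ of $\Lc$ is the frame given by
\[
\mathrm d\phi=-\sigma_k(\phi)\dd\z^k,\qquad\mathrm d\mu=\nu_k(\phi)\dd\z^k,\qquad(\phi_s,\mu_s)=(\id,0).
\]
For a Lipschitz driver, $P_{[s,t]}f$ solves $\partial_tf=\dot z^k\Lc_kf$, and $P^\dagger_{[s,t]}g$ solves $\partial_tg=-\dot z^k\Lc_k^*g$. Differentiate these equations in $x$ and use $\mathrm d\rho=-(\dv\sigma_k)(\phi)\rho\dd\z^k$. This gives
\begin{equation}\label{jets}
\mathrm d\Lambda=\mathsf m_k(\phi)\Lambda\dd\z^k,\qquad\mathrm d\Lambda^\dagger=\mathsf m^\dagger_k(\phi)\Lambda^\dagger\dd\z^k,
\end{equation}
where
\[
\mathsf m_k=\begin{pmatrix}\nu_k&0\\ \nabla\nu_k&D\sigma_k^\top+\nu_k\end{pmatrix},\qquad
\mathsf m_k^\dagger=\begin{pmatrix}-\nu_k&0\\ \nabla(\dv\sigma_k-\nu_k)&D\sigma_k^\top-\nu_k\end{pmatrix}.
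\]
By \ref{R2}, \eqref{jets} holds for every $\z$.

Now let $\Lc\in\Nc^\gamma$. Fix a smooth even function $\psi$ on $\R^d$, equal to $1$ near the origin and supported in the open unit ball. For $n\ge0$ let $\Pi_n$ be the Fourier multiplier with symbol $\psi(2^{-n}\,\cdot)$ on $\mathbb Z^d$. For $f\in C^\gamma$ we have the standard bounds $|\Pi_nf|_{C^\gamma}\le C|f|_{C^\gamma}$ and
\begin{equation}\label{LP}
\begin{aligned}
|\nabla^j\Pi_nf|&\le C_j2^{n(j-\gamma)}|f|_{C^\gamma},&&j\ge1,\\
|\nabla^j\Delta^{-1}(\Pi_n-\Pi_{n-1})f|&\le C_j2^{n(j-2-\gamma)}|f|_{C^\gamma},&&j\ge0,\ n\ge1.
\end{aligned}
\end{equation}
Let $\Lc^n$ have coefficients $\Pi_n\sigma$ and $\Pi_n\nu$. For $n\ge1$ and $\theta\in[0,1]$, set
\[
\Lc^{n,\theta}=(1-\theta)\Lc^{n-1}+\theta\Lc^n.
\]

We next write $\Lc^n_k-\Lc^{n-1}_k$ in divergence form. Put $\beta=(\Pi_n-\Pi_{n-1})\sigma_k$ and
\[
\omega^{ij}=\Delta^{-1}(\partial_j\beta^i-\partial_i\beta^j),\qquad\zeta=\nabla\Delta^{-1}\dv\beta,\qquad\xi=\nabla\Delta^{-1}(\Pi_n-\Pi_{n-1})\nu_k.
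\]
Then $\beta^j=\zeta^j-\partial_i\omega^{ij}$ and $(\Pi_n-\Pi_{n-1})\nu_k=\dv\xi$. Integration by parts shows that $\Lc^n_k-\Lc_k^{n-1}$ is the operator defined by
\[
\mathsf B^n_k=\begin{pmatrix}0&(\zeta-\xi)^\top\\-\xi&\omega\end{pmatrix}.
\]
The principal block $\omega$ is skew-symmetric. Applying \eqref{LP} to $\sigma$, $\dv\sigma$ and $\nu$, we get
\begin{equation}\label{Bn}
|\nabla^j\mathsf B^n_k|\le C_j2^{n(j-1-\gamma)}|\Lc|_{\Nc^\gamma}.
\end{equation}

A \emph{window of generation $n\ge1$} is an interval $W=[s,t]\subset I$ of length at most $4^{-n}$ whose endpoints are multiples of $4^{-n-1}$. Let $P^{n,\theta}_W$ be the propagator of $\Lc^{n,\theta}$ over $W$, and set
\[
\mathsf Q^{n,\theta}_W=4^n\int_s^t\big(P^{n,\theta}_{[s,r]}\big)^\#\mathsf B^n_k\dd\z^k_r,\qquad
e_n=\sup_{W,\theta}\Big(|P^{n,\theta}_W|+\sup_x|\mathsf Q^{n,\theta}_W|\Big).
\]
By \eqref{pullback}, the principal block of $\mathsf Q_W^{n,\theta}$ is skew-symmetric. From now on we fix $\kappa\in(0,\gamma-\gamma_H)$.

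\begin{lemma}\label{lem:window}
For $\z=\Z$ we have $\PP(e_n>2^{-n\kappa})\le C2^{-n}$, where $C$ is uniform over bounded subsets of $\Nc^\gamma$.
\end{lemma}

\begin{proof}
Let $\ell=2^{-n}$. Let $-V_k$ be the vector fields of $\Lc^{n,\theta}$, and let $\mathsf m_k,\mathsf m^\dagger_k$ be the matrices in \eqref{jets} for $\Lc^{n,\theta}$. Take $M_k$ block diagonal, with blocks
\[
\begin{pmatrix}-(\mathsf m_k^\dagger)^\top&4^n\mathsf B^n_k\\0&\mathsf m_k\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}0&V_k\\0&0\end{pmatrix}.
\]
By \eqref{jets} and \eqref{pullback}, the solution of $\mathrm d\Gamma=M_k(\phi)\Gamma\dd\Z^k$ over a window $W$ has blocks
\[
\begin{pmatrix}(\Lambda^\dagger)^{-\top}&(\Lambda^\dagger)^{-\top}\mathsf Q_W^{n,\theta}\\0&\Lambda\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}1&\phi(x)-x\\0&1\end{pmatrix},
\]
where $\phi$ is lifted to $\R^d$. By \eqref{LP} and \eqref{Bn}, the fields $V$ and $M$ satisfy the hypotheses of Proposition \ref{pro:cocycle}. We apply it with $Q=3$ and an exponent $\kappa_1\in(\kappa,\gamma-\gamma_H)$. There are at most $C4^n$ windows of generation $n$. So for large $n$, outside an event of probability $C2^{-n}$, we have $e_n\le C2^{-n\kappa_1}\le2^{-n\kappa}$.
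\end{proof}

\subsection{Gluing the scales}
Let $\lfloor r\rfloor_n$ be the largest multiple of $4^{-n}$ not exceeding $r$. Let $\chi$ be equal to $1$ on $(-\infty,2]$, equal to $0$ on $[3,\infty)$, and affine in between. For $0\le r<t$, define
\begin{equation}\label{Ltr}
\Lc(t,r)=\Lc^0+\sum_{n\ge1}\chi_n(t,r)\,(\Lc^n-\Lc^{n-1}),\qquad\chi_n(t,r)=\chi\big(4^n(t-\lfloor r\rfloor_n)\big).
\end{equation}
This is the regularization of $\Lc$ at scale $\sqrt{t-r}$ mentioned in the introduction. To describe it, set
\[
r_n(t)=\big(\lfloor t\rfloor_n-2\cdot4^{-n}\big)_+,\qquad\theta_n(t)=1-4^n(t-\lfloor t\rfloor_n).
\]
Let $W_n(t)=[r_n(t),r_n(t)+4^{-n}]$ if $t\ge2\cdot4^{-n}$, and let $W_n(t)$ be empty otherwise.

We have $\chi_n(t,r)>0$ if and only if $r\ge r_n(t)$. In that case $\chi_n=\theta_n(t)$ inside $W_n(t)$, and $\chi_n=1$ outside it. Moreover, if $\chi_{n+1}>0$, then $t-r<\frac34\cdot4^{-n}$ and so $\chi_n=1$. Hence the points $r_n(t)$ increase to $t$, and $W_n(t)\subset[r_n(t),r_{n+1}(t)]$. Up to endpoints,
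\[
\Lc(t,r)=\begin{cases}\Lc^0&\text{on }[0,r_1(t)],\\ \Lc^{n,\theta_n(t)}&\text{on }W_n(t),\\ \Lc^{n,1}&\text{on }[r_n(t),r_{n+1}(t)]\setminus W_n(t).\end{cases}
\]

Let $U_{t;r}$ be the propagator of the piecewise constant family $\Lc(t,\cdot)$ from time $0$ to time $r<t$, and let $U^n_t=U_{t;r_n(t)}$. The interval $[r_n(t),r_{n+1}(t)]$ splits into at most three windows of generation $n$. So $U^{n+1}_t$ is obtained by multiplying $U^n_t$ on the left by at most three frames of the form $P^{n,\theta}_W$. With the convention $\mathsf Q_\emptyset=0$, we define
\[
\mathsf R^n_t=\sum_{1\le m<n}(U^m_t)^\#\mathsf Q^{m,\theta_m(t)}_{W_m(t)},\qquad
\mathbf U(\Lc,\z)=(U,\mathsf R):=\lim_{n\to\infty}(U^n,\mathsf R^n)
\]
whenever the limit exists, and we write $\mathbf U(\Lc)=\mathbf U(\Lc,\Z)$. The principal block of $\mathsf R$ is skew-symmetric, $U_0=\id$, and $(U_t,\mathsf R_t)$ depends only on the driver on $[0,t]$.

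Suppose that $e_m\le2^{-m\kappa}$ for all $m\ge n_0$. By \eqref{product} and the observation following it, the limit exists and $[U^m_t]\le C_\kappa[U_t^{n_0}]$ for $m\ge n_0$. Using also \eqref{pullback}, we obtain
\begin{equation}\label{tail}
\mathbf d(U_t,U_t^n)+\sup_x|\mathsf R_t-\mathsf R_t^n|\le C_\kappa[U^{n_0}_t]^2\,2^{-n\kappa},\qquad n\ge n_0,\ t\in I.
\end{equation}
For fixed $n$, the pair $(U^n_t,\mathsf R^n_t)$ is built from a bounded number of factors. As $t$ varies, these involve finitely many time intervals and parameters in $[0,1]$. By \ref{R2}, $\sup_t[U^n_t]$ and $\sup|\mathsf R^n|$ are therefore finite. For the same reason,
\begin{equation}\label{finite}
\begin{gathered}
(U^n,\mathsf R^n)\text{ depends continuously, uniformly in }t,\\
\text{on }\z\text{ and on }(\sigma,\nu)\text{ in the supremum norm.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:poly}
Suppose that the coefficients of $\Lc$ are trigonometric polynomials. Then $\mathbf U(\Lc,\z)$ is a lift for every geometric $p$-rough path $\z$, and it depends continuously on $\z$. For a Lipschitz driver it satisfies \eqref{represent}.
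\end{lemma}

\begin{proof}
There is $n_1$ such that $\Lc^n=\Lc$ for $n\ge n_1$. Then $\mathsf R=\mathsf R^{n_1+1}$ and $U_t=P_{[r_{n_1+1}(t),t]}U^{n_1+1}_t$, where $P$ is the propagator of $\Lc$. This proves existence, and continuity in $\z$ uniformly in $t$.

Let $z$ be Lipschitz. The sum in \eqref{Ltr} is finite and is Lipschitz in $t$, uniformly in $r$. Moreover $\Lc(t,r)=\Lc$ when $t-r\le4^{-n_1}$. Hence $U_t=U_{t;t}$ is smooth in $x$ and Lipschitz in $t$. For $t\notin4^{-n_1}\mathbb Z$ and almost every $r$,
\[
\partial_t\Lc(t,r)=-\sum_n4^n\mathbf 1_{W_n(t)}(r)\,(\Lc^n-\Lc^{n-1}).
\]
Duhamel's formula gives, for almost every $t$,
\[
\partial_tU_t=\dot z^k_t\Lc_kU_t-U_t\sum_n4^n\int_{W_n(t)}U_{t;r}^{-1}(\Lc_k^n-\Lc_k^{n-1})U_{t;r}\,\dot z^k_r\dd r.
\]
For $r\in W_n(t)$ we have $U_{t;r}=P^{n,\theta_n(t)}_{[r_n(t),r]}U^n_t$. By \eqref{pullback}, the last sum is thus the operator defined by $\mathsf R_t$. This is \eqref{represent}.

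For a general $\z$, the path $t\mapsto U_t$ is a uniform limit of the paths associated with Lipschitz drivers. It is therefore continuous.
\end{proof}

\section{Existence, uniqueness and stability}\label{sec:existence}

\begin{proof}[Proof of Theorems \ref{thm:solvability} and \ref{thm:stability}]
\emph{Step 1: convergence of the construction.}
Let $E_{n_0}(\Lc)$ be the event that $e_n\le2^{-n\kappa}$ for all $n\ge n_0$. By Lemma \ref{lem:window}, its complement has probability at most $C2^{-n_0}$. Hence $\mathbf U(\Lc)$ exists almost surely, and $\mathsf R$ is bounded by \eqref{tail}.

\emph{Step 2: continuity in the coefficients.}
Let $\Lc^{(m)}$ be as in Theorem \ref{thm:stability}(a). Denote by $d_m$ the distance between $\mathbf U(\Lc^{(m)})$ and $\mathbf U(\Lc)$, and by $d_{m,n}$ the distance between the corresponding pairs $(U^n,\mathsf R^n)$. Let $D_m$ and $D$ be the values of $\sup_t[U^{n_0}_t]$ for $\Lc^{(m)}$ and $\Lc$. On $E_{n_0}(\Lc^{(m)})\cap E_{n_0}(\Lc)$, the bound \eqref{tail} gives
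\[
d_m\le d_{m,n}+C_\kappa(D_m^2+D^2)2^{-n\kappa},\qquad n\ge n_0.
\]
By \eqref{finite}, $d_{m,n}\to0$ and $D_m\to D$ almost surely as $m\to\infty$. Letting $m\to\infty$ and then $n\to\infty$, we find
\[
\limsup_{m\to\infty}\PP(d_m>\epsilon)\le2C2^{-n_0}\qquad\text{for every }\epsilon>0.
\]
Since $n_0$ is arbitrary, $d_m\to0$ in probability.

\emph{Step 3: existence, uniqueness and stability.}
Apply Step 2 to the sequence $\Lc^{m}$ of truncations of $\Lc$. There are a subsequence $(m_j)$ and an event $\Omega_\Lc$ of probability one on which $\mathbf U(\Lc^{m_j})\to\mathbf U(\Lc)$. On this event $t\mapsto U_t$ is continuous, by Lemma \ref{lem:poly}. So $\mathbf U(\Lc)$ is a lift. Proposition \ref{pro:energy} now gives Theorem \ref{thm:stability}(a), and all of Theorem \ref{thm:solvability} except \eqref{energy}.

\emph{Step 4: the energy equality.}
If $2\nu=\dv\sigma$, then each $\Lc^m_k$ is skew-symmetric. The classical solutions for $\Lc^m$ therefore satisfy \eqref{energy}, and this identity is stable under convergence in $\Bc$. By Lemma \ref{lem:poly} and Proposition \ref{pro:energy} it holds for $u(\Lc^m)$. Hence it holds for $u(\Lc)$ on $\Omega_\Lc$.

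\emph{Step 5: smooth coefficients.}
If $\Lc$ is smooth, then $((P_{[0,t]})_t,0)$ is also a lift. Let $\hat u(\Lc,\z)$ be the weak solution driven by it. By \ref{R2} and Proposition \ref{pro:energy}, $\hat u$ is jointly continuous in $\z$ and in $(\sigma,\nu)\in C^\infty$. For Lipschitz drivers this lift satisfies \eqref{represent}, so $\hat u$ is the classical solution. Approximating $\Z$ by Lipschitz paths and using Lemma \ref{lem:poly}, we obtain $\hat u(\Lc^m,\Z)=u(\Lc^m)$. Letting $m=m_j\to\infty$ gives $\hat u(\Lc,\Z)=u(\Lc)$ on $\Omega_\Lc$. Theorem \ref{thm:stability}(b) follows from the continuity of $\hat u$ in $\z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:NS}]
All the frames used above are now unitary on $L^2$. It is therefore enough to prove Proposition \ref{pro:energy} for lifts with unitary frames. Let $\tilde{\mathcal A}=U^{-1}\Delta U+\mathcal R$. The equation for $v=U^{-1}u$ is
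\[
\partial_tv=\tilde{\mathcal A}v-\mathcal B_t(v,v),\qquad\mathcal B_t(f,g)=U_t^{-1}\big[(\nabla^\perp\Delta^{-1}U_tf)\cdot\nabla U_tg\big].
\]
The operator $\nabla^\perp\Delta^{-1}$ maps $L^2$ into $L^4$, and $W^{1,2}\subset L^4$. Since $U_t$ is unitary, it follows that
\[
\langle\mathcal B_t(f,g),g\rangle=0,\qquad|\mathcal B_t(f,g)|_{W^{-1,2}}\le C|f|_{L^2}|g|_{W^{1,2}}.
\]
Hence the Fourier--Galerkin approximations are bounded in $\Bc$ by $C|u_0|_{L^2}$, and their time derivatives are bounded in $L^2(I;W^{-1,2})$. By the Aubin--Lions lemma, a subsequence converges strongly in $L^2(I;L^2)$ and weakly in $L^2(I;W^{1,2})$. The limit is a solution.

If $v,v'\in\Bc$ and $h=v'-v$, then for every $\epsilon>0$,
\[
|\langle\mathcal B(v',v')-\mathcal B(v,v),h\rangle|=|\langle\mathcal B(h,v),h\rangle|\le\epsilon|h|_{W^{1,2}}^2+C_\epsilon|v|^2_{W^{1,2}}|h|_{L^2}^2.
\]
Uniqueness follows from Gronwall's lemma. If $\mathbf U^m\to\mathbf U$, the same estimate applies to $v^m-v$, with the additional source term $(\tilde{\mathcal A}^m-\tilde{\mathcal A})v-(\mathcal B^m-\mathcal B)(v,v)$. The operators $(U^m_t)^{-1}$ are uniformly bounded on $W^{-1,2}$, and by density they converge strongly there. So the source term tends to $0$ in $L^2(I;W^{-1,2})$ by dominated convergence, and we conclude as in Proposition \ref{pro:energy}.
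\end{proof}

\section{Sharpness of the exponent}\label{sec:sharp}

Let $N_j=2^{j^2}$ and
\[
w(y)=\sum_{j\ge1}N_j^{-\gamma_H}\cos(2\pi N_jy).
\]
This lacunary series belongs to $C^{\gamma_H}(\T)$. Fix $t\in(0,T]$. For a function $g$ on $[0,t]$, set
\[
\mathcal E(g)=\int_0^t\!\!\int_0^t\frac{|g_r-g_s|^2}{|r-s|^{2-2H}}\dd r\dd s.
\]

\begin{lemma}\label{lem:infinite}
Let $Y$ be a real fractional Brownian motion of index $H$, and let $B,B'$ be Brownian motions, the three processes being independent. Let $y\in\T$ and
\[
g_r=w(y+Y_r+B_r)-w(y+Y_r+B'_r).
\]
Then $\mathcal E(g)=\infty$ almost surely.
\end{lemma}

\begin{proof}
Let $h_j=N_j^{-1/H}$. For $(r,s)\in[t/4,t/2]\times[1,2]$, set
\[
D_j(r,s)=N_j^{\gamma_H}(g_{r+sh_j}-g_r).
\]
The intervals $[h_j,2h_j]$ are disjoint, and $N_j^{-2\gamma_H}h_j^{2H-1}=1$. Hence, for $j_0$ large enough,
\begin{equation}\label{lower}
\mathcal E(g)\ge\frac14\sum_{j\ge j_0}\iint D_j(r,s)^2\dd r\dd s.
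\end{equation}

Fix $(r,s)$. Since $N_{j+1}/N_j\to\infty$ and $0<\gamma_H<1$, the quantity
\[
\sum_{i<j}(N_i/N_j)^{1-\gamma_H}+\sum_{i>j}(N_j/N_i)^{\gamma_H}
\]
tends to $0$. Therefore, uniformly in $x\in\T$ and locally uniformly in $\zeta\in\R$,
\[
N_j^{\gamma_H}\big(w(x+\zeta/N_j)-w(x)\big)=\cos2\pi(N_jx+\zeta)-\cos2\pi N_jx+o(1).
\]
The variable $N_j(Y_{r+sh_j}-Y_r)$ has law $\mathcal N(0,s^{2H})$. The corresponding rescaled increments of $B$ and $B'$ tend to $0$ in probability, because $H<1/2$. Conditionally on $Y$, the pair $N_j(y+Y_r+B_r,\,y+Y_r+B'_r)$ converges modulo $1$ to the uniform law on $\T^2$, uniformly in $Y$. It follows that $D_j(r,s)$ converges in law to
\[
-2\sin(\pi\zeta)\,\big(\sin2\pi\vartheta-\sin2\pi\vartheta'\big),
\]
where $\zeta\sim\mathcal N(0,s^{2H})$ and the uniform variables $\vartheta,\vartheta'$ are independent. This limit has no atom at $0$.

Now choose $(r,s)$ uniformly at random, independently of the processes. Then $D_j$ still converges in law to a variable $D$ with no atom at $0$. On the event $\{\mathcal E(g)<\infty\}$, \eqref{lower} forces $D_j\to0$ in probability. Thus $\PP(\mathcal E(g)<\infty)\le\PP(|D|\le\epsilon)$ for every $\epsilon>0$, which proves the lemma.
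\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
By \eqref{energy}, the solution operators are contractions of $L^2$. After complexification it is therefore enough to consider $u_0=e^{2\pi\mathrm ikx_1}f_0(x_2)$, with $f_0$ smooth and $k\in\mathbb Z$. If $k=0$, then $u^m_t=(e^{t\Delta/2}f_0)(x_2+Z^1_t)$. For $k\ne0$ we have to show that $\E|u_t^m|_{L^2}^2\to0$.

Let $z$ be the piecewise linear interpolation of $Z$ on a uniform partition of $[0,t]$, and let $\tilde z_r=z_t-z_{t-r}$. Then $\tilde z$ interpolates the fractional Brownian motion $\tilde Z_r=Z_t-Z_{t-r}$. The classical solution driven by $z$ is $e^{2\pi\mathrm ikx_1}f_t(x_2)$, where, by the Feynman--Kac formula,
\[
f_t(y)=e^{-2\pi^2k^2t}\,\E_B\Big[f_0(y+\tilde z^1_t+B_t)\exp\Big(2\pi\mathrm ik\int_0^tw_m(y+\tilde z^1_r+B_r)\dd\tilde z^2_r\Big)\Big].
\]
We write $|f_t(y)|^2$ as an expectation over two independent Brownian motions $B,B'$. The phase is then $2\pi k\int\bar g\dd\tilde Z^2$. Here $\bar g$ is the step function obtained by averaging
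\[
w_m(y+\tilde z^1+B)-w_m(y+\tilde z^1+B')
\]
over each interval of the partition. For every deterministic step function $\bar g$, extended by zero,
\[
\E\Big(\int\bar g\dd\tilde Z^2\Big)^2=\frac{H(1-2H)}2\iint_{\R^2}\frac{|\bar g_r-\bar g_s|^2}{|r-s|^{2-2H}}\dd r\dd s.
\]
This is checked directly for indicators of intervals and follows in general by polarization. Since $\tilde Z^2$ is independent of $(\tilde Z^1,B,B')$, we may average over it first. With $c=\pi^2H(1-2H)$, this gives
\[
\E|f_t(y)|^2\le|f_0|_{L^\infty}^2\,\E\,e^{-c\,\mathcal E(\bar g)}.
\]

By Fatou's lemma, $\mathcal E$ is lower semicontinuous under pointwise convergence. We first let the mesh tend to $0$, using \ref{R1} and Theorem \ref{thm:stability}(b), and then let $m\to\infty$. We obtain
\[
\limsup_{m\to\infty}\E|u^m_t|_{L^2}^2\le|f_0|_{L^\infty}^2\int_\T\E\,e^{-c\,\mathcal E(g)}\dd y,
\]
where $g$ is as in Lemma \ref{lem:infinite} with $Y=\tilde Z^1$. By that lemma the right hand side vanishes.

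Finally, the limit found in the theorem tends to $\bar u_0$ as $t\downarrow0$, whereas a limit in $\Bc$ would tend to $u_0$. This proves the last assertion.
\end{proof}

\appendix
\section{Auxiliary results}

\subsection{A reversible representation of fractional Brownian motion}

\begin{lemma}\label{lem:OU}
Let $H<1/2$. On a suitable probability space there are a fractional Brownian motion $(Z_t)_{t\in\R}$ in $\R^K$, an increasing family of $\sigma$-fields $(\mathcal Y^-_s)$ and a decreasing family $(\mathcal Y_s^+)$ with the following properties. For $s\le t$, the increment $Z_t-Z_s$ is measurable with respect to both $\mathcal Y_t^-$ and $\mathcal Y_s^+$. For every $s$ and every bounded measurable function $F$ on $C(\R_+;\R^K)$,
\[
\E\big[F(Z_{s+\cdot}-Z_s)\mid\mathcal Y_s^-\big]=\E\big[F(Z_{s-\cdot}-Z_s)\mid\mathcal Y_s^+\big].
\]
\end{lemma}

\begin{proof}
Since $0<2H<1$, there is $c_H>0$ such that the measure $\mathfrak m(\mathrm d\lambda)=c_H\lambda^{-1-2H}\mathrm d\lambda$ on $(0,\infty)$ satisfies
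\[
2\int(1-e^{-\lambda t})\,\mathfrak m(\mathrm d\lambda)=t^{2H},\qquad t\ge0.
\]
Let $Y^k_t(h)$, for $t\in\R$, $k\le K$ and $h\in L^2(\mathfrak m)$, be the centered Gaussian process with covariance
\[
\E\,Y^k_t(h)Y^l_s(h')=\delta_{kl}\int e^{-\lambda|t-s|}h(\lambda)h'(\lambda)\,\mathfrak m(\mathrm d\lambda).
\]
This is a mixture of Ornstein--Uhlenbeck covariances, so it is positive definite. As $\epsilon\to0$, the variables $Y_t(\mathbf 1_{[\epsilon,\infty)})-Y_0(\mathbf 1_{[\epsilon,\infty)})$ converge in $L^2$. Their limit $Z_t$ satisfies $\E|Z^k_t-Z^k_s|^2=|t-s|^{2H}$, so it is a fractional Brownian motion. Let $\mathcal Y^-_s$ and $\mathcal Y^+_s$ be the completed $\sigma$-fields generated by $(Y_r)_{r\le s}$ and $(Y_r)_{r\ge s}$. The measurability statement is clear.

For $t\ge s$, the variable $Y_t(h)-Y_s(e^{-\lambda(t-s)}h)$ is orthogonal to all $Y_r(h')$ with $r\le s$. Thus the conditional law of $(Y_t)_{t\ge s}$ given $\mathcal Y^-_s$ depends only on $Y_s$, and the first conditional expectation is a function of $Y_s$. The reflection $t\mapsto2s-t$ preserves the law of $Y$ and fixes $Y_s$. Hence the second conditional expectation is the same function of $Y_s$.
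\end{proof}

\subsection{Products of matrices}

\begin{lemma}\label{lem:product}
Let $m\le N$ and $\eta\sqrt N(1+2\lceil\log_2N\rceil)\le1$. Let $G_n$ and $b_n$, $0\le n<m$, be square matrices such that
\[
|G_n-1-b_n|\le\eta^2,\qquad\Big|\sum_{n=i}^{j-1}b_n\Big|\le\eta\sqrt{j-i}\quad\text{for }0\le i<j\le m.
\]
Then $|G_{j-1}\cdots G_i-1|\le2\eta\sqrt{j-i}$ for $0\le i<j\le m$.
\end{lemma}

\begin{proof}
We show by induction on $l=j-i$ that
\[
\Big|G_{j-1}\cdots G_i-1-\sum_{n=i}^{j-1}b_n\Big|\le\eta^2l\,\big(1+2\lceil\log_2l\rceil\big).
\]
The right hand side is at most $\eta\sqrt l$, so this implies the claim. The case $l=1$ is an assumption. For $l\ge2$, split the product as $G''G'$, with $l'=\lfloor l/2\rfloor$ factors in $G'$ and $l''=\lceil l/2\rceil$ factors in $G''$. Then
\[
G''G'-1=(G''-1)+(G'-1)+(G''-1)(G'-1).
\]
By the induction hypothesis, the last term is bounded by $4\eta^2\sqrt{l'l''}\le2\eta^2l$. Both $\lceil\log_2l'\rceil$ and $\lceil\log_2l''\rceil$ are at most $\lceil\log_2l\rceil-1$. Adding the three bounds completes the induction.
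\end{proof}

\begin{thebibliography}{DGHT19}

\bibitem[AV25]{AV} S.~Armstrong and V.~Vicol. Anomalous diffusion by fractal homogenization. \emph{Ann. PDE} 11, 2025.

\bibitem[BG17]{BG} I.~Bailleul and M.~Gubinelli. Unbounded rough drivers. \emph{Ann. Fac. Sci. Toulouse Math.} 26, 2017.

\bibitem[BCL26]{BCL} A.~Blessing Neamtu, D.~Crisan and O.~Lang. Global well-posedness and quantitative Hurst parameter estimation for fluid equations driven by fractional transport noise. arXiv:2604.05910.

\bibitem[CV10]{CV} L.~Caffarelli and A.~Vasseur. Drift diffusion equations with fractional diffusion and the quasi-geostrophic equation. \emph{Ann. of Math.} 171, 2010.

\bibitem[CC98]{CC} P.~Carmona and L.~Coutin. Fractional Brownian motion and the Markov property. \emph{Electron. Commun. Probab.} 3, 1998.

\bibitem[CF09]{CF} M.~Caruana and P.~Friz. Partial differential equations driven by rough paths. \emph{J. Differential Equations} 247, 2009.

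\bibitem[CHR26]{CHR} M.~Colombo, E.~Hess-Childs and K.~Rowan. Effective Lagrangian regularity and the uniqueness threshold for random H\"older velocity fields. arXiv:2608.05931.

\bibitem[CQ02]{CQ} L.~Coutin and Z.~Qian. Stochastic analysis, rough path analysis and fractional Brownian motions. \emph{Probab. Theory Related Fields} 122, 2002.

\bibitem[DGHT19]{DGHT} A.~Deya, M.~Gubinelli, M.~Hofmanov\'a and S.~Tindel. A priori estimates for rough PDEs with application to rough conservation laws. \emph{J. Funct. Anal.} 276, 2019.

\bibitem[FV10]{FV} P.~Friz and N.~Victoir. \emph{Multidimensional Stochastic Processes as Rough Paths}. Cambridge University Press, 2010.

\bibitem[HH18]{HH} A.~Hocquet and M.~Hofmanov\'a. An energy method for rough partial differential equations. \emph{J. Differential Equations} 265, 2018. arXiv:1707.07470.

\bibitem[HHN25]{HHN} A.~Hocquet, M.~Hofmanov\'a and T.~Nilssen. Unbounded rough drivers, rough PDEs and applications. arXiv:2501.01186.

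\bibitem[HLN21]{HLN} M.~Hofmanov\'a, J.-M.~Leahy and T.~Nilssen. On a rough perturbation of the Navier--Stokes system and its vorticity formulation. \emph{Ann. Appl. Probab.} 31, 2021.

\bibitem[JNO16]{JNO} P.~E.~T.~Jorgensen, K.-H.~Neeb and G.~\'Olafsson. Reflection positive affine actions and stochastic processes. arXiv:1601.06668.

\bibitem[KR81]{KR} N.~V.~Krylov and B.~L.~Rozovskii. Stochastic evolution equations. \emph{J. Soviet Math.} 16, 1981.

\bibitem[LSU68]{LSU} O.~A.~Ladyzhenskaya, V.~A.~Solonnikov and N.~N.~Ural'tseva. \emph{Linear and Quasi-linear Equations of Parabolic Type}. American Mathematical Society, 1968.

\bibitem[LS26]{LS} X.-M.~Li and S.~Sobczak. Navier--Stokes with a fractional transport noise as a limit of multi-scale dynamics. arXiv:2601.21762.

\bibitem[Lyo98]{Ly} T.~Lyons. Differential equations driven by rough signals. \emph{Rev. Mat. Iberoamericana} 14, 1998.

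\bibitem[LZ88]{LZ} T.~Lyons and W.~Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158, 1988.

\bibitem[MM23]{MM} T.~Matsuda and A.~Mayorcas. Pathwise uniqueness for multiplicative Young and rough differential equations driven by fractional Brownian motion. arXiv:2312.06473.

\bibitem[MP22]{MP} T.~Matsuda and N.~Perkowski. An extension of the stochastic sewing lemma and applications to fractional stochastic calculus. arXiv:2206.01686.

\bibitem[NV26]{NV} T.~Nilssen and J.~P.~Vean. Higher order unbounded rough drivers. arXiv:2609.05353.

\bibitem[Osa87]{Os} H.~Osada. Diffusion processes with generators of generalized divergence form. \emph{J. Math. Kyoto Univ.} 27, 1987.

\bibitem[Par79]{Pa} E.~Pardoux. Stochastic partial differential equations and filtering of diffusion processes. \emph{Stochastics} 3, 1979.

\bibitem[Sil10]{Si} L.~Silvestre. H\"older estimates for advection fractional-diffusion equations. arXiv:1009.5723.

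\end{thebibliography}

\end{document}
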